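\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\link}{\mathcal L}
\newcommand{\ep}{\epsilon}
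\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\HH}{\mathit{HH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[A Landau--Ginzburg model for singular instanton homology]{A Landau--Ginzburg model for singular instanton homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K18, 57R58; Secondary 14F08}
\keywords{Instanton homology, Khovanov homology, arc algebra, bordered theory, matrix factorization, affine Grassmannian}

\begin{abstract}
The Khovanov homology of an $n$-bridge link can be computed from coherent sheaves on a resolved slice in the affine Grassmannian. We write down a linear function on this slice and show that replacing sheaves by matrix factorizations of this function produces Kronheimer and Mrowka's singular instanton homology $I^\sharp$ with integer coefficients, together with its spectral sequence from Khovanov homology. The proof constructs a curved $A_\infty$ deformation of Khovanov's arc algebra by counting instantons. It then shows that the link homology of any such deformation is determined by the eigenvalues of its curvature.
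\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Overview}
Theorems~\ref{thmA} and~\ref{thmB} below give a formula for the singular instanton homology $I^\sharp(\link;\ZZ)$ of an arbitrary link $\link\subset S^3$. The formula involves no gauge theory. For a link with $n$ bridges, $I^\sharp$ is the group of morphisms between two matrix factorizations of one explicit function on a smooth $2n$-dimensional variety over $\ZZ$. The same formula gives every page of the Kronheimer--Mrowka spectral sequence \cite{KM1}.

Cazassus, Herald, Kirk and Kotelskiy \cite{CHKK} propose to compute singular instanton homology by cutting a link along punctured spheres. They ask for a bordered theory, in which a sphere with $2n$ punctures receives an $A_\infty$ algebra and a tangle receives a module. We construct such an algebra for every $n$. It is a deformation of Khovanov's arc algebra, and the real problem is to decide which one. Its higher products count instantons over families of metrics of arbitrarily large dimension, and we know no way to compute them directly.

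We get around this by giving each of the $2n$ punctures its own local coefficient. When the two ends of an arc carry different coefficients, the algebra acquires a curvature. The eigenvalues of the curvature can be computed to first order from the instanton homology of the unknot. A calculation of Hochschild cohomology shows that this small amount of information determines the homology of every link, integrally.

\subsection*{Statement of results}
Let $S_n$ be the scheme over $\ZZ$ of chains of $\cO[z]$-modules
$$\cO[z]^2=L_0\supset L_1\supset\cdots\supset L_{2n}$$
such that each $\ell_i=L_{i-1}/L_i$ is a line bundle killed by $z-1$, and $L_{2n}$ is spanned by the columns of a matrix
$$\begin{pmatrix}A(z)&zB(z)\\ C(z)&D(z)\end{pmatrix},\qquad A,D\text{ monic of degree }n,\quad \deg B,\deg C<n .$$
This matrix is unique, and $S_n$ is smooth of relative dimension $2n$. Writing $B_j,C_j$ for the coefficients of $z^j$, define
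\begin{equation}\label{eq:W}
W=B_{n-1}+C_{n-1}+(-1)^n(B_0+C_0).
\end{equation}
Let $\MF_n$ be the $\ZZ/2$-graded derived category of coherent matrix factorizations of $W$ on $S_n$ \cite{EP}. Any coherent sheaf killed by $W$ is an object. We use the sheaf
$$\cE=\cO(-1,\dots,-1)\quad\text{on}\quad\{L_{2j}=(z-1)^jL_0\text{ for all }j\}\cong(\PP^1)^n .$$

The divisor $\iota\colon S^i=\{L_{i+1}=(z-1)L_{i-1}\}\to S_n$ is a $\PP^1$-bundle $\pi\colon S^i\to S_{n-1}$, and $\iota^*W=\pi^*W$. This gives a functor $\cup_i=\iota_*(\ell_i^{-1}\otimes\pi^*-)$ from $\MF_{n-1}$ to $\MF_n$. Let $\cap_i$ be its right adjoint, and put
$$\Psi_i=\Cone(\cup_i\cap_i\to\mathrm{id}).$$
Let $\beta$ be a word in the standard generators of the braid group on $2n$ strands, and $\Psi_\beta$ the corresponding composite of the $\Psi_i$. We take the generators to be the crossings for which the edge map in the cube of \cite{KM1} goes from the turnback smoothing to the identity smoothing. Every link is the plat closure of such a word, because a full twist does not change a plat closure.

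\begin{theoremABC}\label{thmA}
If $\link$ is the plat closure of $\beta$, then
$$I^\sharp(\link;\ZZ)\cong\Hom^*_{\MF_n}(\cE,\Psi_\beta\cE).$$
More precisely, the complex on the right, filtered by the cube of cones, is filtered quasi-isomorphic to Kronheimer and Mrowka's cube complex. The two spectral sequences starting from Khovanov homology therefore agree, with any coefficients.
\end{theoremABC}

Theorem~\ref{thmA} comes from a recognition principle. A \emph{deformation} of the arc algebra is a curved $A_\infty$ structure depending on formal parameters $z_1,\dots,z_{2n}$, with a prescribed leading term. It has a \emph{critical value} $v_\ep$ for each $\ep\in\{\pm1\}^{2n}$ of sum zero, and it assigns a filtered \emph{link complex} to each $\beta$. These notions are defined in Section~\ref{sec:prelim}. Put $\tau_i=\sqrt{z_i}$ and
\begin{equation}\label{eq:period}
t=\frac{\tau_1\tau_3\cdots\tau_{2n-1}}{\tau_2\tau_4\cdots\tau_{2n}},\qquad \Pi_\ep=2\sum_i\ep_i\Big(\tau_i+\frac t{\tau_i}\Big).
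\end{equation}
A \emph{wall} for $\ep$ is a locus on which the $z_i$ with $\ep_i=1$ equal the $z_j$ with $\ep_j=-1$, in some order. A deformation has \emph{Seiberg--Witten type} if, for every $\ep$, the function $v_\ep-\Pi_\ep$ and its differential vanish along every wall.

\begin{theoremABC}\label{thmB}\hspace{1cm}
\begin{enumerate}
\item Singular instantons define a deformation of Seiberg--Witten type. Its link complexes are Kronheimer and Mrowka's cube complexes.
\item Any two deformations of Seiberg--Witten type have filtered quasi-isomorphic link complexes.
\end{enumerate}
\end{theoremABC}

The name reflects the fact that $2(\tau+\tau^{-1})$ is a primitive of $x\,dz/z$ on the curve $x^2=z+z^{-1}-2$, a singular member of the family of \cite{SW}.

\subsection*{Some context/history}
Kronheimer and Mrowka \cite{KM1} identified the first differential in their spectral sequence with that of Khovanov's complex. The higher differentials are defined by counting instantons. The pillowcase program of Hedden, Herald and Kirk \cite{HHK}, continued in \cite{CHKK}, seeks a computable replacement in terms of curves in the traceless character variety of the four-punctured sphere. It has been confirmed for several families of knots; see \cite{Wu} for recent examples.

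In another direction, Baldwin, Li, Sivek and Ye \cite{BLSY} construct a spectral sequence from knot Floer homology to instanton knot homology, and the preprint \cite{Iso} identifies sutured instanton homology with sutured Heegaard Floer homology. Sutured instanton homology is defined over $\CC$. These results therefore describe the reduced group $I^\natural(K;\CC)$, but not the torsion, the groups over $\FF_2$ used in \cite{CHKK}, or the differentials from Khovanov homology. We know of no earlier algebraic formula for $I^\sharp(\link;\ZZ)$.

Many ingredients of the proof are borrowed. With $W$ replaced by zero, the chains of lattices and the functors $\cup_i,\Psi_i$ are those of Cautis and Kamnitzer \cite{CK}. The relation between their sheaves and the arc algebra was studied by Stroppel and Webster \cite{StW} and by Anno and Nandakumar \cite{AN}. The leading term of our curvature is the one found by Batson and Seed \cite{BS} and developed by Gorsky and Hogancamp \cite{GH}. Products defined by instantons on polygons go back to Fukaya \cite{Fu}, and cutting down by holonomy along lines in the singular surface appears in work of Daemi and Scaduto \cite{DS}. The plan of identifying a Floer category through deformation theory is Seidel's \cite{Se}. Abouzaid and Smith \cite{AS} applied it to the arc algebra in a setting where the deformation is trivial, and Barmeier and Wang \cite{BW} found nontrivial deformations of extended arc algebras. The potential \eqref{eq:W}, the recognition principle and the curved instanton algebra appear to be new.

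\subsection*{Organization}
Section~\ref{sec:prelim} defines deformations, critical values and link complexes. Section~\ref{sec:slice} shows that matrix factorizations give deformations of Seiberg--Witten type. Section~\ref{sec:HH} calculates the relevant Hochschild cohomology, and Section~\ref{sec:walls} deduces Theorem~\ref{thmB}(2). Gauge theory enters only in Sections~\ref{sec:instanton} and~\ref{sec:values}, which prove Theorem~\ref{thmB}(1) and Theorem~\ref{thmA}. Section~\ref{sec:future} records consequences and open questions. Appendix~\ref{app} lists the standard homological algebra that we use.

\section{Preliminaries}\label{sec:prelim}

Fix $n$ and put $m=2n$. Let
$$R=\ZZ[\zeta^{\pm1}],\qquad u=\zeta+\zeta^{-1}-2 .$$
Let $K$ be an algebraic closure of $\QQ(\zeta)$ and $\tau\in K$ a square root of $\zeta$. We use formal variables $w=(w_1,\dots,w_m)$ and set $z_i=\zeta(1+w_i)$ and $\tau_i=\tau(1+w_i)^{1/2}$. Thus $t$ and $\Pi_\ep$ lie in $K[[w]]$.

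\subsection{The arc algebra}
The letters $a,b,c$ denote crossingless matchings of $m$ points, and $o$ is the matching $(12)(34)\cdots$. Write $|ab|$ for the number of circles in $\bar ab$. The Frobenius algebra $R[x]/(x^2-u)$, with $\Delta(1)=x\otimes1+1\otimes x$, defines Khovanov's arc algebra $H$ \cite{Kh1,BN}. We regard $H$ as a category whose objects are the matchings. It has central elements $x_1,\dots,x_m$, and $H(a,b)$ is free on one generator $1_{ab}$ over
$$D_{ab}=R[x_1,\dots,x_m]\big/\big(x_i^2-u,\ x_i-x_j\text{ for each arc $(i,j)$ of $a$ or $b$}\big).$$
Call $b$ and $c$ \emph{adjacent} if they differ by one saddle. In that case
\begin{equation}\label{eq:saddle}
1_{ab}1_{bc}=\begin{cases}1_{ac}&\text{if the saddle merges two circles of $\bar ab$,}\\ (x_i+x_j)1_{ac}&\text{if it splits a circle into circles through $i$ and $j$.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:recognize}
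Let $H'$ be an $R$-linear category with the same objects and with central elements $x_i$. Suppose $H'(a,b)$ is free over $D_{ab}$ on an element $1_{ab}$, that $1_{aa}$ is the identity, and that \eqref{eq:saddle} holds up to units of $R$. Then rescaling the $1_{ab}$ by units gives an isomorphism $H'\cong H$.
\end{lemma}

\begin{proof}
The least number of saddles leading from $b$ to $c$ is $n-|bc|$ \cite{Kh2}. Along a shortest sequence every saddle is a merge, so $1_{bc}$ is a unit times a product of generators between adjacent matchings. Hence every product $1_{ab}1_{bc}$ in $H'$ is a unit $\gamma(a,b,c)$ times its value in $H$. Triple products of generators in $H$ are nonzero, as one sees by setting every $x_i$ equal to $\sqrt u$. Associativity therefore makes $\gamma$ a cocycle, and it is the coboundary of $\gamma(o,-,-)$.
\end{proof}

Call $\ep\in\{\pm1\}^m$ \emph{balanced} if $\sum\ep_i=0$, and \emph{compatible} with $a$ if every arc of $a$ joins opposite signs. Over $K$ the Frobenius algebra splits, and $H\otimes K$ is a product of matrix algebras indexed by the balanced $\ep$. The simple module $M_\ep$ is one-dimensional at each compatible matching, and $(-1)^{i+1}x_i$ acts on it by $\ep_i(\tau-\tau^{-1})$.

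\subsection{Deformations and their critical values}
Give each $w_i$ degree $2$. Let $C^d$ be the space of Hochschild cochains of the category $H$, with coefficients in $H[w]$, for which the number of inputs plus the degree in $w$ equals $d$. Put
$$\kappa=\sum_i(-1)^{i+1}w_ix_i,\qquad \mu^{(2)}=(\text{product of }H)+\kappa\in C^2 .$$
The cohomology of $(C,[\mu^{(2)},-])$ is denoted by $\HH$.

\begin{definition}
A \emph{deformation} $\cA$ is a curved $\ZZ/2$-graded $A_\infty$ structure on $H[[w]]$, placed in even degree, of the form $\mu^{(2)}+\mu^{(4)}+\mu^{(6)}+\cdots$ with $\mu^{(d)}\in C^d$.
\end{definition}

In other words, the product is that of $H$ modulo $w$, and the curvature is $\kappa$ modulo $w^2$. Setting $w=0$ gives an uncurved $A_\infty$ structure $\cA_0$ on $H$.

Hochschild classes act on modules. Since $H\otimes K$ is separable, the actions on the $M_\ep$ give a ring isomorphism
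$$\ev=(\ev_\ep)\colon \HH\otimes K\longrightarrow\prod_\ep K[w].$$
Modules with a scalar curvature are recalled in Appendix~\ref{app}.

\begin{lemma}\label{lem:values}
For each balanced $\ep$ there is a unique $v_\ep\in K[[w]]$ such that, over $K[[w]]$, the deformation $\cA$ has a module of curvature $v_\ep$ whose reduction modulo $w$ has cohomology $M_\ep$. If two deformations first differ in degree $d$, by the cocycle $\gamma$, then their functions $v_\ep$ differ by $\ev_\ep(\gamma)$ plus terms of degree greater than $d$.
\end{lemma}

\begin{proof}
Construct the module structure on $M_\ep[[w]]$ degree by degree. The obstructions lie in $\Ext^*(M_\ep,M_\ep)[w]=K[w]\cdot\mathrm{id}$, and each is absorbed into $v_\ep$. This proves existence and the last statement. Given two such modules, with curvatures $v$ and $v'$, the morphisms between them form a factorization of $v-v'$. Its reduction has one-dimensional cohomology, so it has a minimal model of rank one. The odd differential of that model vanishes, so $v=v'$.
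\end{proof}

We call $v_\ep$ the \emph{critical values}. The same definition applies over any power series ring over $K$, and commutes with base change. An even Hochschild cocycle $f$ of $\cA$ acts on the module of Lemma~\ref{lem:values} by a scalar $\ev_\ep(f)\in K[[w]]$. This scalar is the derivative of $v_\ep$ in the direction $f$, and it is multiplicative for the cup product.

Let $J_\ep$ be the ideal generated by the coefficients of
$$p_+(y)-p_-(y),\qquad p_\pm(y)=\prod_{\ep_i=\pm1}(y-w_i).$$
It is a generically reduced complete intersection whose zero set is the union of the $n!$ walls. So $J_\ep$ is radical, and $J_\ep^2$ consists of the functions which vanish along each wall together with their differentials. Thus $\cA$ has Seiberg--Witten type exactly when $v_\ep\equiv\Pi_\ep\bmod J_\ep^2$ for all $\ep$.

\subsection{The link complex of a deformation}
Let $P_\beta$ be Khovanov's complex of projective $H$-modules for the tangle $\beta o$, with edge maps from the turnback smoothing to the identity smoothing. A \emph{lift} of $P_\beta$ is a finitely filtered $\ZZ/2$-graded $A_\infty$ module over $\cA_0$ whose $E_1$ page, with its differential, is $P_\beta$, the parity being that of the homological degree.

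\begin{lemma}\label{lem:lift}
A lift exists and is unique up to filtered quasi-isomorphism. It extends over any uncurved formal family of $A_\infty$ structures through $\cA_0$. Its value at $o$ depends only on the products of $\cA_0$ with at most $r+2$ inputs, where $r$ is the length of $\beta$.
\end{lemma}

\begin{proof}
By transfer, a lift can be placed on the underlying group of $P_\beta$. Give an operation the degree (number of algebra inputs) plus (increase in filtration). Degrees are odd, the degree one part is prescribed, and the higher parts are governed by $\Ext^*_H(P_\beta,P_\beta)$. Braids act by autoequivalences \cite{Kh1,BN} and $P_o$ is projective, so this Ext algebra is concentrated in degree zero. There are thus no obstructions to existence, uniqueness or extension. The differential involves only operations of degree at most $r$, which gives the last claim.
\end{proof}

\begin{definition}
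The \emph{link complex} of $\cA$ for the word $\beta$ is the value at $o$ of the lift of $P_\beta$. It is a filtered complex of $R$-modules.
\end{definition}

\section{The slice and its matrix factorizations}\label{sec:slice}

\subsection{The slice}
Let $\cM$ be the affine space of monic $2\times2$ matrix polynomials
$$M(y)=y^n+M^{(1)}y^{n-1}+\cdots+M^{(n)} .$$
Let $\cS$ be the scheme over $\ZZ[w]$ of chains $\cO[y]^2=L_0\supset\cdots\supset L_m=M(y)L_0$ in which $\ell_i=L_{i-1}/L_i$ is a line bundle killed by $y-w_i$. Let $S\subset\cS$ be the fibre over $w=0$, and $F\subset S$ the fibre over $M=y^n$. We grade everything by $\deg y=\deg w_i=2$, so that $\deg M^{(j)}=2j$.

The scheme $\cS$ is open in an iterated $\PP^1$-bundle over $\ZZ[w]$, and its relative tangent bundle has a filtration with quotients $\ell_i^2$. Multiplication by $y$ on $L_0/L_m$ is the block companion matrix of $M$. This identifies $\cS$ with the pullback of the Grothendieck resolution $\widetilde\gl_m\to\gl_m$ to $\cM$. In particular $\cS\to\cM$ is projective. The conjugation map $GL_m\times\cM\to\gl_m$ is smooth, since its source is the open set of triples $(Y,e_1,e_2)$ for which the vectors $Y^je_k$, $j<n$, form a basis.

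The block unitriangular group acts freely on block Hessenberg matrices with identity subdiagonal, and the companion matrices form a slice for this action. Hence $\cS$ is a Hamiltonian reduction of $\widetilde\gl_m$ and is symplectic over $\ZZ[w]$. The action of $GL_2$ has moment map $-M^{(1)}$. Consequently, for a constant matrix $\varphi$, the relative critical scheme of
$$W_\varphi=\tr(\varphi M^{(1)})$$
is the scheme of $\varphi$-invariant chains.

For a matching $a$, let $S_a\subset F$ be defined by $L_j=y^{(j-i+1)/2}L_{i-1}$ for all arcs $(i<j)$ of $a$. Let $\cE_a$ be the line bundle $\bigotimes\ell_i^{-1}$ on $S_a$, where $i$ runs over the left endpoints. It is a square root of the canonical bundle. A point of the scheme $S_{ab}=S_a\cap S_b$ assigns a lattice, up to powers of $y$, to each region of the planar diagram $\bar ab$, with neighbouring lattices across each circle. The regions form a tree, so $S_{ab}$ is an iterated $\PP^1$-bundle of dimension $|ab|$. In particular $S_a$ has no $2$-forms, and the $S_a$ are cleanly intersecting Lagrangians.

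\subsection{The arc algebra from sheaves}
Let $W$ be a function on a neighbourhood of $F$ in $\cS$ that vanishes on $F$. We compute morphisms with \v Cech complexes for a finite affine cover, completed in $w$. Each $S_a$ is cut out of $S$ by $n$ successive divisors, defined by sections of bundles $\ell_j\ell_i^{-1}$. So $\cE_a$ is an iterated cone of tensor products of the $\ell_i^{\pm1}$. Since $W$ kills $\cE_a$, which has no negative self-Ext groups, the differential can be corrected so that its square is $W$. The line bundles extend to $\cS$, and we extend the differential $\partial$ arbitrarily. This gives a curved dg category $\cC(W)$ with curvature $\partial^2-W$. Modulo $w$ it is the full subcategory of $\MF(S,W)$ on the $\cE_a$. We shift $\cE_a$ by the parity of $n-|oa|$.

\begin{lemma}\label{lem:spinor}
Work over an algebraically closed field $k$ of characteristic zero. Let $p$ be a $k[[w]]$-valued relative critical point of $W$ whose reduction $\bar p\in F$ is nondegenerate. Then $\cC(W)$ has a module of curvature $-W(p)$ whose reduction has one-dimensional cohomology at $a$ if $\bar p\in S_a$, and is acyclic at $a$ otherwise.
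\end{lemma}

\begin{proof}
By the Morse lemma, $W-W(p)$ is a split quadratic form on the formal neighbourhood of $p$. Restrict to this neighbourhood and take morphisms into the spinor factorization. If $\bar p\in S_a$, then $S_a$ is smooth of half dimension and $W$ vanishes on it, so $\cE_a$ is itself a spinor factorization near $\bar p$.
\end{proof}

\begin{proposition}\label{prop:arc}
Let $\varphi$ be a matrix over $R$ with trace zero and $\varphi^2=u$. Then $\cC(W_\varphi)$ has graded minimal model $(H[w],\mu^{(2)})$. On cohomology modulo $w$, the functor $\cup_i$ is isomorphic to Khovanov's cup functor.
\end{proposition}

\begin{proof}
First let $\varphi$ be the universal $2\times2$ matrix, over $\ZZ[\varphi]$. Giving its entries degree $2$ extends the ordinary cohomological grading to factorizations, and we use this grading for the moment.

Since $S_a$ and $S_b$ are Lagrangian, their excess bundle is $\Omega_{S_{ab}}$, and the square of the canonical bundle of $S_{ab}$ is the product of those of $S_a$ and $S_b$. The Picard group of $S_{ab}$ is torsion free. Hence the sheaf $\mathcal Ext^{\,n-|ab|+p}(\cE_a,\cE_b)$ is $\Omega^p_{S_{ab}}$. The Hodge cohomology of $S_{ab}$ is free and lies on the diagonal. By parity, $\Hom(\cE_a,\cE_b)$ is therefore even and free over $\ZZ[\varphi]$, with $\binom{|ab|}p$ generators in degree $n-|ab|+2p$. Let $1_{ab}$ be the lowest generator.

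Adjoin the eigenvalues $\alpha_\pm$ of $\varphi$ and invert $\alpha_+-\alpha_-$. The resulting ring has points in every characteristic, so the only integers invertible in it are $\pm1$. The critical points $p_\ep$ are now nondegenerate and indexed by the balanced $\ep$, with $\varphi$ acting on $\ell_i$ by $\alpha_{\ep_i}$. The point $\bar p_\ep$ lies on $S_a$ exactly when $\ep$ is compatible with $a$. In coordinates adapted to the clean intersection, the local morphism complex is $\Omega^\bullet_{S_{ab}}$ with contraction by the vector field of $\varphi$. So $\Hom(\cE_a,\cE_b)$ is a sum of rank one modules, one for each $\bar p_\ep\in S_{ab}$, and $1_{ab}$ generates each of them. At a common critical point a product of generators is a generator, because factorizations of a nondegenerate quadratic form of even rank form a semisimple category over any field.

Let $\kappa_i$ be the class of the coefficient of $w_i$ in the curvature. It is central. We have $W_\varphi(p_\ep)=-\sum\alpha_{\ep_i}w_i$, so by Lemma~\ref{lem:spinor} the element $\kappa_i$ acts at $p_\ep$ by $\alpha_{\ep_i}$. Put $x_i=\kappa_i$ for odd $i$ and $x_i=\tr\varphi-\kappa_i$ for even $i$. Then $x_i$ satisfies the characteristic equation of $\varphi$, and $x_i=x_j$ along arcs. Multiplication on $1_{ab}$ maps the corresponding version of $D_{ab}$ to $\Hom(\cE_a,\cE_b)$. These are free modules with generators in the same degrees, so the determinant of this map is an integer. It is invertible after localization, so the map is an isomorphism.

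Let $b,c$ be adjacent. For a merge, $1_{ab}1_{bc}$ is an integer multiple of $1_{ac}$, by degree. For a split, it is a linear form times $1_{ac}$ that vanishes at all critical points where $x_i\ne x_j$, hence an integer multiple of $(x_i+x_j-\tr\varphi)1_{ac}$. In both cases localization shows that the integer is $\pm1$. Near a critical point $\cup_i$ is a Kn\"orrer equivalence, so the same reasoning shows that it takes $1_{ab}$ to $\pm1_{\cup_ia,\cup_ib}$ and dots to the corresponding dots. These signs form a cocycle, hence a coboundary.

Now specialize $\varphi$ to $R$. Lemma~\ref{lem:recognize} identifies the cohomology with $H$, and the curvature is $\kappa$ modulo $w^2$. Return to the grading with $\deg y=2$ and $\deg\varphi=0$. The $x_i$ have degree zero. The degrees of the $1_{ab}$ are additive, so they become zero after shifting the objects. A graded minimal model then lies in $C^2$, and equals $\mu^{(2)}$.
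\end{proof}

\subsection{Two potentials of Seiberg--Witten type}
Put $z=\zeta(1+y)$. On the open set where $M_{11}(-1)$ is invertible, define
$$\tilde t=(-1)^nM_{11}(-1)\Big/\prod_{i\text{ even}}(1+w_i),\qquad W_{P,Q}=\Res\frac{PM_{12}+QM_{21}}{M_{11}}\,\frac{dz}z ,$$
where $\Res$ is the sum of the residues at the zeros of $M_{11}$. We use two choices of $(P,Q)$:
$$\text{(I)}\quad P=1,\ \ Q=(z-\tilde t)^2/z;\qquad\qquad\text{(II)}\quad P=1-\tilde t/z,\ \ Q=z-\tilde t .$$

For $\zeta=1$ and $w=0$, choice (II) is \eqref{eq:W}. Indeed, there is a unique multiple of the first column of $M$ whose addition to the second makes the upper right entry divisible by $z$. This identifies the open set with $S_n$, with $A=M_{11}$, $C=M_{21}$ and $zB\equiv M_{12}\bmod A$. The residue theorem gives $\Res(C/A)\,dz=C_{n-1}$ and $\Res(C/A)\,dz/z=-C_0/A(0)$, and likewise for $B$.

\begin{proposition}\label{prop:model}
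For either choice, $\cC(W_{P,Q})$ has a minimal model which is a deformation of Seiberg--Witten type. Its link complex is $\Hom(\cE_o,\Psi_\beta\cE_o)$.
\end{proposition}

\begin{proof}
Write $W=W_{P,Q}$ and $\varphi(y)=\left(\begin{smallmatrix}0&Q\\ P&0\end{smallmatrix}\right)$, with $\tilde t$ replaced by $t$. Let $\varphi_0$ be its value at $y=w=0$, so that $\varphi_0^2=u$. The term of lowest degree in $W$ is $W_{\varphi_0}$. Introduce a variable $\hbar$ of degree $-2$ and the homogeneous potential
\begin{equation}\label{eq:rees}
\hbar^{-1}W(\hbar^jM^{(j)},\hbar w).
\end{equation}
Its cohomology category modulo $w$ is free over $R[\hbar]$, by the parity argument above. By Proposition~\ref{prop:arc} it is generated in degree zero. The degree zero part maps isomorphically to the specializations at $\hbar=0$ and at $\hbar=1$, and it contains the linear coefficients of the curvature. So a graded minimal model specializes at $\hbar=1$ to a deformation, and $\cup_i$ is still Khovanov's functor on cohomology.

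\smallskip\noindent\emph{Critical values.}
The matrix $\varphi(y)$ is diagonalizable over $K[[w,y]]$, with eigenvalues $\pm(z-t)/\sqrt z$. Split $L_0$ accordingly. Let $p_\ep$ be the chain whose $i$th step multiplies the summand $\ep_i$ by $y-w_i$.

Along a wall, $M$ is the scalar $p(y)=\prod_e(y-w_e)$, where $e$ runs over the matched pairs. There $\tilde t=t$ and $W(p_\ep)=0$. Consider a tangent vector $(\dot M,\dot w)$ to $\cS$ at such a point, where the $w_e$ are distinct. For $e=(i,j)$, the matrix $-\dot M(w_e)/p'(w_e)$ is triangular with respect to an eigenline of $\varphi(w_e)$, and has diagonal entries $\dot w_i$ and $\dot w_j$. Hence
$$-dW=-\sum_e\frac{\tr\big(\varphi(w_e)\dot M(w_e)\big)}{p'(w_e)(1+w_e)}=\sum_i\ep_i\Big(\tau_i-\frac t{\tau_i}\Big)\frac{dz_i}{z_i}.$$
This equals $d\Pi_\ep$, because the coefficient $2\sum\ep_i/\tau_i$ of $dt$ vanishes on the wall. In particular $p_\ep$ is a relative critical point over each wall.

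The critical point $\bar p_\ep$ is nondegenerate. To see this, apply the change of basis that diagonalizes $\varphi(y)$. Then $\bar p_\ep$ is fixed by the grading, and the lowest term of $W$ has nondegenerate Hessian there. Terms of higher degree do not change the determinant of the Hessian. So $\bar p_\ep$ extends to a unique critical point over $K[[w]]$, which agrees with $p_\ep$ over the walls. Lemma~\ref{lem:spinor} now gives $v_\ep\equiv\Pi_\ep\bmod J_\ep^2$.

\smallskip\noindent\emph{The link complex.}
Set $w=0$. The normal bundle of $S^i$ is $\ell_i^{-2}$, and $\cap_i=\pi_*(\ell_i\otimes\iota^!-)$. Let $b'$ be obtained from $b$ by capping off $i$ and $i+1$. If $(i,i+1)$ is an arc of $b$, then $\cap_i\cE_b$ is an extension of two copies of $\cE_{b'}$ of the same parity, and it splits since odd morphisms vanish. Otherwise $S_b$ meets $S^i$ in a divisor which $\pi$ maps isomorphically to $S_{b'}$, and the adjunction formula gives $\cap_i\cE_b=\cE_{b'}$. So $\cup_i$ and $\cap_i$ preserve sums of the objects $\cE_a$. By uniqueness of adjoints they act there as Khovanov's cup and cap, and the counit is the saddle. Therefore the module $a\mapsto\Hom(\cE_a,\Psi_\beta\cE_o)$, with its cube filtration, is a lift of $P_\beta$.
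\end{proof}

\section{Calculation of the Hochschild cohomology}\label{sec:HH}

In this section we work over $R$, with $\varphi=\left(\begin{smallmatrix}0&u\\ 1&0\end{smallmatrix}\right)$ and $W=W_\varphi$. The important feature of $\varphi$ is that it is not a scalar over any residue field of $R$. Let $Z\subset\cS$ be the scheme of $\varphi$-invariant chains, and put
$$\Gamma=H^0(Z,\cO),\qquad\chi_r=M^{(r)}_{21},\qquad I=(\chi_1,\dots,\chi_n)\subset\Gamma .$$
On $Z$ the matrix $M$ commutes with $\varphi$, so $M=M_{11}+M_{21}\varphi$. Thus $I$ defines the locus $Z'\subset Z$ where $M$ is scalar. Over $K$, the scheme $Z$ is the disjoint union of the sections $p_\ep$. So $\Gamma\otimes K=\prod_\ep K[w]$ and $I\otimes K=\prod_\ep J_\ep$.

\begin{theorem}\label{thm:HH}
The odd part of $\HH$ vanishes. The map $\ev$ is injective on $\HH$, with image $\Gamma$. Moreover $\Gamma\cap\prod_\ep J_\ep^2=I^2$.
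\end{theorem}

The proof uses three lemmas.

\begin{lemma}\label{lem:flat}
The schemes $Z$ and $Z'$ are complete intersections in $\cS$, of codimensions $m$ and $m+n$, and they are flat over $R$.
\end{lemma}

\begin{proof}
It suffices to show that their geometric fibres over $R$ have dimensions at most $m$ and $n$. Stratify by the clusters of equal $w_i$, which can be treated independently. On $Z'$ each cluster has even size. If $\varphi$ has distinct eigenvalues, there are finitely many invariant chains for each $w$, and the bounds are clear.

Otherwise we may assume that $\varphi$ is nilpotent and nonzero. Consider a cluster of size $k$ at $y=0$. Define the height of an invariant lattice $L$ as the largest $h$ with $\varphi L\subset y^hL$. A lattice of height $0$ has exactly one invariant sublattice of colength one, and that sublattice has height $1$. For a lattice of height $h>0$, one such sublattice has height $h+1$ and an affine line of them has height $h-1$. A chain starts at height $0$, so it descends at most $k/2$ times. Counting its position, the cluster contributes at most $1+\lfloor k/2\rfloor\le k$ to the dimension. On $Z'$ the last step is a descent to a prescribed lattice, so the contribution is at most $k/2$.
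\end{proof}

The next lemma is an integral version of a special case of Broer's vanishing theorem \cite{Br}.

\begin{lemma}\label{lem:vanish}
$H^q(Z,\cO)=0$ for $q>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flat}, $\cO_Z$ has a Koszul resolution by the relative forms $\Omega^p$. So it suffices to show $H^q(\cS,\Omega^p)=0$ for $q>p$. Write $\ell^\lambda=\bigotimes\ell_i^{\lambda_i}$. Since $\bigotimes\ell_i$ is trivial, $\Omega^p$ is filtered by the bundles $\ell^\lambda$ where $\lambda\in\{0,2\}^m$ has $p$ zeros. Let $h(\lambda)$ be the largest degree in which $\ell^\lambda$ has cohomology on $\widetilde\gl_m$ over $\ZZ$. By flat base change it is enough to prove
\begin{equation}\label{eq:bound}
h(\lambda)\le\#\{i:\lambda_i=0\}\qquad\text{for }\lambda\in\{0,1,2\}^m .
\end{equation}

If $\lambda$ is nonincreasing, then $\ell^\lambda$ has no higher cohomology on the cotangent bundle of the flag variety over any field \cite[Theorem 2]{KLT}; every prime is good for $GL_m$. Filtering by powers of $w$ and working in one polynomial degree at a time gives $h(\lambda)\le0$.

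Otherwise choose $i$ with $\lambda_i<\lambda_{i+1}$, and let $f$ be the map forgetting the $i$th step of the flag. Its source is the zero scheme of a section of $\cO(2)\otimes\det V^{-1}$ on $\PP(V)$, where $V=L_{i-1}/L_{i+1}$. We display only the entries $i,i+1$ of $\lambda$. Pushing forward the Koszul resolution gives:
\begin{itemize}
\item $Rf_*\ell^{(0,1)}=V=Rf_*\ell^{(1,0)}$;
\item $Rf_*\ell^{(1,1)}=\det V\oplus\det V$;
\item $Rf_*\ell^{(2,0)}=[\det V\to\Sym^2V]$, in degrees $-1,0$;
\item $Rf_*\ell^{(0,2)}=[\ker(V\otimes V\to\det V)\to\det V]$, in degrees $0,1$.
\end{itemize}
So exchanging entries that differ by one preserves $h$. Since $V\otimes V$ is an extension of $\Sym^2V$ by $\det V$, we also obtain $h(0,2)\le\max\{h(2,0),\,h(1,1)+1\}$. Now \eqref{eq:bound} follows by induction on the number of zeros and then on the number of inversions.
\end{proof}

\begin{lemma}\label{lem:generate}
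Let $(T,W_T)$ be a smooth quasi-projective graded $R$-scheme with a potential, and $F_T$ a closed invariant subset. Every graded coherent factorization on $S\times T$ supported on $F\times F_T$ lies in the thick subcategory generated by the $\cE_a\boxtimes G$ with $G$ supported on $F_T$.
\end{lemma}

\begin{proof}
We omit $T$ from the notation, and all factorizations are supported over $F$. By induction on $n$ it suffices to show that they lie in the thick subcategory $\mathcal T$ generated by the images of the $\cup_i$. A point of $F$ is a closed path in the tree of lattices, so it backtracks. Hence $F\subset\bigcup S^i$, and every factorization is an iterated extension of pushforwards from the $S^i$. We show by induction on $i$ that these lie in $\mathcal T$.

The $\PP^1$-bundle $S^i$ has a section $\sigma$ such that factorizations on $\sigma$ push forward into $\mathcal T$. For $i>1$, take $\sigma=S^{i-1}\cap S^i$. For $i=1$, take $L_1/yL_0$ to be the first coordinate line. This line is never $\varphi$-invariant, so $\sigma$ misses the critical locus, and factorizations supported there are zero. Thus twisting by $\cO(\pm\sigma)$ does not affect whether a pushforward from $S^i$ lies in $\mathcal T$. It follows that $\iota_*(\ell_i^r\otimes\pi^*G)\in\mathcal T$ for all $r$ and $G$. Every coherent factorization on a $\PP^1$-bundle has a two-term resolution by objects $\ell_i^r\otimes\pi^*G$, namely the functorial resolution of a regular sheaf.
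\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HH}]
Let $G$ be a graded factorization of $W\otimes1-1\otimes W$ on $\cS\times_{R[w]}\cS$. The spaces $\Phi(G)(a,b)=\Hom(\cE_a\boxtimes\cE_b^\vee,G)$ form a bimodule over $\cC(W)$, and $\Phi(\cO_\Delta)$ is the diagonal bimodule. By Proposition~\ref{prop:arc}, the target of the map
$$\Theta\colon\End(\cO_\Delta)\longrightarrow\End(\Phi(\cO_\Delta))$$
computes $\HH$. The map $\Theta$ is unital and linear over $R[\cM][w]$. Locally, the source is the Koszul complex of the partial derivatives of $W$. By Lemmas~\ref{lem:flat} and~\ref{lem:vanish} its cohomology is $\Gamma$, which is even.

We claim that $\Theta$ is a quasi-isomorphism. This can be checked modulo $w$, where there is no curvature. If $G=\cE_a\boxtimes\cE_b^\vee$, then $\Phi(G)$ is a representable bimodule, so $\Hom(G,\cO_\Delta)\to\Hom(\Phi G,\Phi\cO_\Delta)$ is a quasi-isomorphism. By Lemma~\ref{lem:generate}, applied to each factor, the same holds for every $G$ supported on $F\times F$. Take $G$ to be the Koszul complex of the coordinates of $\cM$ acting on $\cO_\Delta$. We find that the Koszul complex of these coordinates on $\Cone(\Theta)$ is acyclic. The coordinates have positive degree, and the cohomology of the cone is bounded below. So the cone is acyclic, by the graded Nakayama lemma.

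The map $\ev_\ep\circ\Theta$ is unital, and functions act on its target through their values at $p_\ep$. Functions on $\cM$ separate the sections $p_\ep$, so $\ev_\ep\circ\Theta$ is restriction to $p_\ep$. By Lemma~\ref{lem:flat}, $\Gamma$ is torsion free over $R$, so $\ev$ is injective.

Finally, by Lemmas~\ref{lem:flat} and~\ref{lem:vanish}, the Koszul complex of $\chi_1,\dots,\chi_n$ on $\Gamma$ computes $H^*(Z',\cO)$. It therefore has no cohomology in negative degrees. Hence $\Gamma/I=H^0(Z',\cO)$ is torsion free and $I/I^2$ is free over $\Gamma/I$. So $\Gamma/I^2$ is torsion free, which is the last assertion.
\end{proof}

\section{Link homology is determined along the walls}\label{sec:walls}

This section proves Theorem~\ref{thmB}(2). First, the critical values determine a deformation.

\begin{lemma}\label{lem:torelli}
Suppose the critical values of $\cA$ and $\cA'$ agree in degrees less than $d$. Then, after an isomorphism, $\cA$ and $\cA'$ agree in degrees less than $d$. The degree $d$ part of $(v'_\ep-v_\ep)_\ep$ lies in $\Gamma$.
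\end{lemma}

\begin{proof}
Suppose the deformations first differ in degree $d'$, by the cocycle $\gamma$. By Lemma~\ref{lem:values}, $\ev(\gamma)$ is the degree $d'$ part of $v'-v$. If $d'<d$, Theorem~\ref{thm:HH} shows that $\gamma$ is a coboundary over $R$, and an isomorphism removes it. If $d'=d$, then $\ev(\gamma)\in\Gamma$.
\end{proof}

Next we use Kn\"orrer periodicity to change the critical values by products, without changing the link complexes.

\begin{lemma}\label{lem:modify}
Let $(f_k,g_k)$ be finitely many pairs of even Hochschild cocycles of $\cA$, with leading terms of degrees $F_k,G_k\ge2$. Suppose $\ev_\ep(f_k)$ and $\ev_\ep(g_k)$ lie in $J_\ep$ for all $\ep$. Then there is a deformation $\cA^\flat$ such that:
\begin{enumerate}
\item $\cA^\flat$ has the same link complexes as $\cA$;
\item $v^\flat_\ep\equiv v_\ep\bmod J_\ep^2$;
\item if further pairs with $F_k+G_k=d$ are added, the construction can be extended so that $v^\flat_\ep$ changes by the sum of $\ev_\ep(f_k)\ev_\ep(g_k)$ over the new pairs, plus terms of degree greater than $d$.
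\end{enumerate}
\end{lemma}

\begin{proof}
Introduce formal variables $r=(r_k)$ and $s=(s_k)$. Since $\HH^{\mathrm{odd}}=0$, the first order family $\mu+\sum(r_kf_k+s_kg_k)$ extends to a curved $A_\infty$ structure $\cA(r,s)$ over $R[[w,r,s]]$. The Gerstenhaber product maps $C^d\times C^{d'}$ to $C^{d+d'-1}$. So we can arrange that the coefficient of $r^is^j$ lies in degrees at least
\begin{equation}\label{eq:degree}
2+\sum_k\big(i_k(F_k-2)+j_k(G_k-2)\big).
\end{equation}
In particular the curvature vanishes at $w=0$. When pairs are added, we extend the family already chosen.

Let $\cK$ be the Koszul factorization of $\sum r_ks_k$ over $R[[r,s]]$. The dg algebra $\End(\cK)$ has cohomology $R$. Taking a diagonal matrix entry modulo $(r,s)$ gives an $R[[r,s]]$-linear quasi-isomorphism $\End(\cK)\to R$, which is not multiplicative. Regard
$$\cA(r,s)\otimes_{R[[r,s]]}\End(\cK)$$
as a curved $A_\infty$ category over $R[[w]]$. The variables $r_k,s_k$ are boundaries in it. So its cohomology category modulo $w$ is $H$, and the linear term of its curvature is $\kappa$. Let $\cA^\flat$ be a minimal model.

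By Lemma~\ref{lem:lift}, the lift of $P_\beta$ extends to a module $\widetilde P(r,s)$ over $\cA(r,s)$ at $w=0$. Then $\widetilde P(r,s)\otimes\End(\cK)$ is a lift for $\cA^\flat$. The map $\End(\cK)\to R$ gives a filtered quasi-isomorphism from its underlying complex to that of $\widetilde P(0,0)$. This proves (1).

Let $v_\ep(r,s)$ be the critical value of $\cA(r,s)$. It vanishes at $w=0$, so the function
\begin{equation}\label{eq:legendre}
v_\ep(r,s)-\sum r_ks_k
\end{equation}
of $(r,s)$ has a unique critical point over $K[[w]]$. Let $v$ be its value there. By the Morse lemma, $\cK$ deforms to a factorization $\cK'$ of $\sum r_ks_k-v_\ep(r,s)+v$. Tensor the module of curvature $v_\ep(r,s)$ with $\Hom(\cK,\cK')$. The result has curvature $v$, and its reduction has cohomology $M_\ep$. So $v^\flat_\ep=v$. The coefficients of the linear terms of \eqref{eq:legendre} lie in $J_\ep$. Hence so do the coordinates of the critical point, and (2) follows.

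For (3), give $r_k$ degree $G_k$ and $s_k$ degree $F_k$. By \eqref{eq:degree}, the terms of \eqref{eq:legendre} involving the $k$th pair are
$$r_k\ev_\ep(f_k)+s_k\ev_\ep(g_k)-r_ks_k$$
together with terms of degree greater than $F_k+G_k$. It follows that at the critical point $r_k$ and $s_k$ have degrees at least $G_k$ and $F_k$ in $w$. Eliminating the new variables first gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}(2)]
Let $\cA$ be the deformation given by choice (I) in Proposition~\ref{prop:model}. Its matrix $\varphi_0$ is the matrix $\varphi$ of Section~\ref{sec:HH}. The function $\chi_r$ defines a Hochschild cocycle of $\cA$. By the homogeneity of \eqref{eq:rees}, this cocycle has leading term $\chi_r\in\Gamma$, in degree $2r$. Its image under $\ev_\ep$ is the value of $\chi_r$ at the critical point. This lies in $J_\ep$, because $M$ is scalar at the critical point over each wall. Since $\HH^{\mathrm{odd}}=0$, every homogeneous element of $\Gamma$ is the leading term of a cocycle of $\cA$. Taking cup products, we see that every homogeneous element of $I$ is the leading term of a cocycle whose values lie in the $J_\ep$.

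Let $\cA'$ be any deformation of Seiberg--Witten type. We claim that for each $d$, some $\cA^\flat$ as in Lemma~\ref{lem:modify} has the same critical values as $\cA'$ in degrees less than $d$. Suppose this holds for $d$. By Lemma~\ref{lem:torelli} and Lemma~\ref{lem:modify}(2), the degree $d$ part of $v'-v^\flat$ lies in $\Gamma\cap\prod J_\ep^2$. By Theorem~\ref{thm:HH} it is a sum of products of two homogeneous elements of $I$. Lift these to cocycles and add them to the list of pairs. Lemma~\ref{lem:modify}(3) gives the claim for $d+2$.

Given $\beta$, take $d$ larger than its length plus two. By Lemmas~\ref{lem:torelli} and~\ref{lem:lift}, $\cA'$ has the same link complex for $\beta$ as $\cA^\flat$, and hence as $\cA$.
\end{proof}

\section{The deformation defined by instantons}\label{sec:instanton}

We use the framework of \cite[Sections 2--5]{KM1} for singular instantons on admissible triples. It provides holonomy perturbations, compactness, gluing and orientations, including over families of broken metrics.

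\subsection{Tangles in a solid torus}
Let $U$ be a solid torus with core $E$, and $\omega$ a radial arc from $E$ to $\partial U$. Our tangles lie in a half-ball disjoint from $E\cup\omega$ and end at $m$ fixed points of $\partial U$. For two tangles, let $Y(T,T')$ be the double of $U$. Its singular set is $\bar TT'$ together with the two cores, and its $w_2$-arc is the double of $\omega$.

The torus $\partial U$ has odd $w_2$ and carries a single flat connection, which is acyclic. So $Y(\varnothing,\varnothing)$ has a single flat connection, which is nondegenerate. Excision along tori \cite[Section 5]{KM1} identifies the homology of $Y(T,T')$ with $I^\sharp(\bar TT')$, naturally for cobordisms in a ball. If $T$ and $T'$ are crossingless, we orient them by checkerboard shading. The flat connections then form a product of $2$-spheres. As in \cite[Section 4.1]{KM2}, we choose a small perturbation that is perfect on this product. The Floer complex $C(T,T')$ is then concentrated in even degree.

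Let $X(T_0,\dots,T_k)$ be obtained from $(\text{polygon with $k+1$ ends})\times\partial U$ by attaching $\mathbb R\times(U,T_j)$ along the $j$th side. Each chord of the polygon gives a hypersurface $Y(T_i,T_j)$. Stretching these hypersurfaces gives a family of broken metrics parametrized by the associahedron. For $k=1$ we use the cylinder and divide by translations.

Orientations can be chosen compatibly with gluing. Choose $I$-orientations, in the sense of \cite{KM1}, for all triangles. The two decompositions of a square then differ by a sign. By associativity of gluing, these signs form a $3$-cocycle on the full simplex spanned by the objects. This cocycle is a coboundary, so the choices can be corrected.

\subsection{Midlines and weights}
The limiting meridional holonomy of a singular connection has eigenlines $L$ and $L^{-1}$. Along an oriented tangle, the orientation singles out $L$. Along a core, the limiting longitudinal holonomy anticommutes with the meridional one, because of $\omega$. It therefore exchanges the eigenlines and gives a canonical unit vector in $L^2$. We call the two square roots of this vector \emph{preferred}.

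For each arc $e$ of each matching choose a midpoint $m_e$, and a point $b_e$ in a fixed short interval of $E$. The points $b_e$ for one matching are distinct. In $X=X(a_0,\dots,a_k)$, each arc of $a_j$ gives a \emph{midline} $\mathbb R\times\{m_e\}$ on the $j$th side. The midlines cut the surface swept out by the tangles into $m$ discs, one for each endpoint, which we call \emph{sheets}.

Along each midline we choose a gauge equivariant section $s_e$ of $\Hom(L_{b_e},L_{m_e})$, depending on the connection and on the time. Either eigenline may be used at $b_e$. The basic sections are matrix coefficients of parallel transport from $b_e$ to $m_e$, averaged over a family of paths such that only a set of measure zero passes through any given interior point. A path, together with the same path preceded by a longitude of $E$, gives two coefficients that do not both vanish. So the basic sections span the line at every connection. We take linear combinations of them, with coefficients depending on time, on the metric parameter, and on the cylinder functions used for holonomy perturbations. On ends and long necks the sections are translation invariant, depend only on the slice, and are nonzero at the critical points. By dominated convergence, $s_e$ is continuous under Uhlenbeck limits, unless a bubble occurs at $b_e$ or $m_e$ at that time.

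At each critical point choose preferred vectors on the two cores. We require them to be close to each other under parallel transport along a fixed doubled radius. Applying the $s_e$ gives vectors in $L$ at the midpoints. Extend these to a trivialization of $L$ over the link, homotopic to the nearly parallel one.

Let $A$ be a connection on $X$ with critical limits, and suppose no $s_e$ vanishes. Applying $s_e$ to a preferred vector and squaring trivializes $L^2$ along each midline. Define three kinds of integers, all additive under gluing:
\begin{itemize}
\item $\nu_i$, the relative degree of $L^2$ on the $i$th sheet;
\item $l=\frac12\sum\nu_i$, the relative degree of $L$ on the union of the sheets;
\item $N$, twice the topological energy, computed after joining the limits to nearby flat connections.
\end{itemize}
The \emph{weight} of $A$ is $q^N\prod\sigma_i^{\nu_i}$, an element of $K[[q-1,\sigma_i-\tau]]$.

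\begin{lemma}\label{lem:integral}
Under the substitution
\begin{equation}\label{eq:subst}
q=t,\qquad\sigma_i=\tau_it^{-1/2},
\end{equation}
every weight becomes a Laurent monomial in the $z_i$. At $w=0$ it equals $\zeta^l$.
\end{lemma}

\begin{proof}
The weight becomes $\prod\tau_i^{\nu_i\pm(N-l)}$, so we must show that $\nu_i\equiv N-l\bmod2$. Continue the chosen preferred vector along each side, from one end to the other. Each sheet meets each side once. So $\nu_i$ has the parity of the number of sides on which this vector arrives at the negative of the chosen one.

The congruence holds on the component of the flat connections, where this number, $N$ and $l$ all vanish. The other components are reached by adding instantons and monopoles \cite[Section 2]{KM1}. An instanton changes $N$ by $2$. A monopole on a sheet changes both $N$ and $l$ by $\pm1$. Neither affects the preferred vectors. A monopole on a core changes $N$ by $\pm1$ and fixes $l$. By Stokes' theorem it turns the canonical vector in $L^2$ once along that side, so it changes the sign of the square root. In each case the congruence is preserved.
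\end{proof}

Thus at $w=0$ we have the local system of \cite{KM2}, whose variable is our $\zeta$.

Let $e$ join an odd point $i$ to an even point $j$. In a generic path of connections, $s_e$ acquires a zero at isolated parameters, and there $(\nu_i,\nu_j)$ jumps by $\pm(2,-2)$. We co-orient this locus so that crossing it multiplies the weight by
$$\rho_e=\sigma_i^2/\sigma_j^2,$$
which is $z_i/z_j$ under \eqref{eq:subst}. A connection on the locus is given the weight it has just before the crossing.

\subsection{The operations}
For a set $J$ of midlines, let $\mathfrak M_J$ be the moduli space, over the family of metrics, of instantons with a marked zero on each midline in $J$. Each marked zero lowers the dimension by one. Choose the data generically, by induction over the faces. We require regularity of these spaces, of the spaces with one further zero, and of the spaces with a degenerate zero. This is possible on cylinders too, since a nonconstant trajectory is an embedded path and cylinder functions separate points and tangent vectors.

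\begin{lemma}\label{lem:relation}
The zero-dimensional parts of $\mathfrak M_J$ are finite. Their weighted counts $\mu^J$ satisfy
\begin{equation}\label{eq:relation}
\sum\pm\,\mu^{J'}\circ\mu^{J''}=\sum_{e\notin J}\pm\,(\rho_e-1)\,\mu^{J\cup\{e\}}.
\end{equation}
The left side runs over the breakings of the polygon into two pieces and the distributions of the marked zeros between them. The signs are given by the Koszul rule, each marked zero being odd.
\end{lemma}

\begin{proof}
Consider a space $\mathfrak M_J$ of dimension at most one, or a zero-dimensional space in which one midline has two marked zeros. A bubble lowers the index by at least $4$. The lines $\mathbb R\times\{b_e\}$ and $\mathbb R\times\{m_e\}$ are all disjoint, so a bubble releases the conditions on at most one midline. A limit with a bubble would therefore have formal dimension at most $-2$, and does not exist. Two zeros cannot collide without bubbling, since a degenerate zero has codimension three. So the zero-dimensional spaces are finite, and the ends of the one-dimensional spaces are the once-broken solutions.

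On a one-dimensional $\mathfrak M_J$, the weight is locally constant away from the finitely many points with a further zero. The weighted count of ends therefore equals the sum of the jumps. A further zero on $e\notin J$ contributes to the right side of \eqref{eq:relation}. A solution with two zeros on one midline $e\in J$ occurs twice, according to which zero is marked. The two jumps have the same weight and opposite signs, so they cancel.
\end{proof}

We now turn \eqref{eq:relation} into a curved $A_\infty$ category. For each arc $e$ of $a$ take an odd variable $\theta_e$ and an even variable $\lambda_e$. Put
$$V_a=\Lambda[\theta_e]\otimes R[\lambda_e],\qquad\partial=\sum_e\Big((\rho_e-1)\frac{\partial}{\partial\theta_e}+\lambda_e\theta_e\Big).$$
Then $[\partial,\theta_e]=\rho_e-1$ and $\partial^2=\sum(\rho_e-1)\lambda_e$. Let
$$\cF(a,b)=\big(C(a,b)\otimes\Hom(V_a,V_b)\big)[[w]] .$$
Its products are sums over $J$. On the first factor we apply $\mu^J$. On the second we compose, inserting at the $j$th object the product of the $\theta_e$ for the midlines of $J$ on the $j$th side. We add $[\partial,-]$ to $\mu_1$.

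Terms in which both pieces of a broken polygon have a marked zero on the same midline vanish, because $\theta_e^2=0$. Commutators with $\partial$ produce the right side of \eqref{eq:relation}. Hence all the $A_\infty$ relations hold, except that $\mu_1^2=[\partial^2,-]$.

The $\lambda_e$ commute with $\partial$ and the $\theta_e$. So the rings $R[\lambda_e]$ act on both sides of $\cF$, and the products are balanced for these actions. Let $\cF^+$ be obtained by adjoining $R[\lambda_e][[w]]$ as a direct summand to each $\cF(a,a)$, entering only through $\mu_2$. Then $\cF^+$ is a curved $A_\infty$ category with curvature
\begin{equation}\label{eq:curv}
\mu_0=\sum_e(\rho_e-1)\lambda_e .
\end{equation}
It is defined over $R[[w]]$ by Lemma~\ref{lem:integral}. The same construction works over $K[[q-1,\sigma_i-\tau]]$.

\subsection{Reduction modulo $w$}
At $w=0$, the operations $\mu^\varnothing$ make the complexes $C(a,b)$ into an uncurved $A_\infty$ category $\mathcal I$.

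\begin{proposition}\label{prop:inst}
A minimal model of $\cF^+$ has a direct factor which is a deformation $\cA^\sharp$, with $\cA^\sharp_0$ quasi-isomorphic to $\mathcal I$. The link complex of $\cA^\sharp$ is Kronheimer and Mrowka's cube complex with local coefficients in $R$.
\end{proposition}

\begin{proof}
Set $w=0$. The product of all the $\theta_e$ spans a subcomplex $R\subset V_a$ which is killed by each $\theta_e$. Morphisms preserving these subcomplexes form a subcategory of $\cF$, with a strict functor to $\mathcal I$. Both the inclusion and this functor are quasi-isomorphisms. Indeed, grade $V_a$ by the degree in $\lambda$ minus the degree in $\theta$. The lowest piece is $R$, each other piece is a finite contractible complex, and the terms with $J\neq\varnothing$ lower the grading. On cohomology, $\lambda_e$ acts, up to a universal sign, by the count of trajectories with one zero on the midline $e$. Call this operator $x_e$. Then $\pm2x_e$ is the operator defined by the Euler class of $L^2$.

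We quote the calculation of \cite[Section 4.1]{KM2}, whose normalization also follows from \cite[Proposition 2.4]{KM3}. With local coefficients, discs and pairs of pants between unlinks act by the Frobenius algebra with
\begin{equation}\label{eq:KM}
x^2=\zeta^{-1}(\zeta-1)^2=u,\qquad\Delta(1)=x\otimes1+1\otimes x .
\end{equation}
(The comparison with Rasmussen's invariant in that paper was corrected in \cite{Go}, and is not used here.) The Euler class acts by $\pm2x$, by a calculation on the $2$-sphere of flat connections; see \cite[Section 8]{KM1}. These identities are stated there in characteristic zero, so they hold in our free $R$-modules. Dotted discs form a basis over $R$, since they pair unimodularly with dotted caps and their number is the rank.

The triangle for empty tangles counts one regular flat connection. So, by the composition law, the product in $H^*(\mathcal I)$ is Khovanov's up to units. By Lemma~\ref{lem:recognize}, $H^*(\mathcal I)\cong H$, with $x_i=x_e$ for the arc $e$ through $i$.

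The cohomology of $\cF^+$ modulo $w$ contains $H$ as a unital ideal, so it is $H\times\prod_aR[\lambda_e]$. The Hochschild complex of a product is quasi-isomorphic to the product of the Hochschild complexes. Degree by degree, a minimal model is therefore isomorphic to a product. Let $\cA^\sharp$ be the first factor. By \eqref{eq:curv} its curvature is $\sum_e(w_i-w_j)x_e=\kappa$ modulo $w^2$. So it is a deformation.

Let $T_\upsilon$ be the resolutions of $\beta o$, indexed by the vertices of a cube. Consider $X(a_0,\dots,a_k,T_\upsilon)$, with the saddles leading to $T_{\upsilon'}$ inserted along the last side at independent heights. The parameter space consists of strips with $k$ marked points on one edge and the heights on the other, modulo translation. Its facets come from collisions of marked points and from breaking of the strip. Coherent orientations exist as before, since the product of a simplex with the cube poset is contractible. Counting instantons therefore makes $a\mapsto\bigoplus_\upsilon C(a,T_\upsilon)$ a filtered $A_\infty$ module over $\mathcal I$. For $k=0$ these are the families of \cite[Section 6]{KM1}, so the value at $o$ is the cube complex.

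By \eqref{eq:KM}, the action of $H$ and the edge maps on the $E_1$ page are Khovanov's up to units. All composites of these maps are nonzero over $R$. So the units form a cocycle on the same contractible complex, and can be removed. The module is thus a lift of $P_\beta$.
\end{proof}

\section{Calculation of the critical values}\label{sec:values}

We work with independent variables $q$ and $\sigma=(\sigma_i)$, and write $v_\ep(q,\sigma)$ for the critical values of $\cF^+$. Under \eqref{eq:subst}, the function
$$\widetilde\Pi_\ep=2q^{1/2}\sum_i\ep_i(\sigma_i+\sigma_i^{-1})$$
becomes $\Pi_\ep$, and the equation $\sigma_i=\sigma_j$ becomes $z_i=z_j$. So it suffices to show that $v_\ep-\widetilde\Pi_\ep$ vanishes to second order along each wall. By restricting the module in Lemma~\ref{lem:values}, we can compute $v_\ep$ from any single object compatible with $\ep$.

\begin{lemma}\label{lem:onewall}
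Let $a$ be a crossingless matching compatible with $\ep$. Then $v_\ep-\widetilde\Pi_\ep$ vanishes to second order along the wall of $a$.
\end{lemma}

\begin{proof}
On this wall every $\rho_e$ equals $1$. The endomorphisms of $a$ are then uncurved, and their cohomology is that of an unlink whose component $e$ has local coefficient $\sigma_e^2$. Its unit is the class of $n$ discs. Create the disc $e$ first and apply \eqref{eq:KM} to that unknot. This gives
$$x_e^2=q(\sigma_e-\sigma_e^{-1})^2,$$
where the factor $q$ appears because solutions of index $4$ have $N=1$. Hence $x_e$ acts on the module for $\ep$ by $\ep_iq^{1/2}(\sigma_e-\sigma_e^{-1})$, where $i$ is the odd end of $e$. To first order in the normal directions, $v_\ep$ is the action of the curvature \eqref{eq:curv} on the cohomology of this module. So $v_\ep=0$ and $dv_\ep=\sum x_e\,d\rho_e=d\widetilde\Pi_\ep$ along the wall.
\end{proof}

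\begin{lemma}\label{lem:symmetry}
Let $g$ be a permutation of the $m$ points preserving a crossingless matching $a$ compatible with $\ep$. Then $v_{g\ep}(q,g\sigma)=v_\ep(q,\sigma)$.
\end{lemma}

\begin{proof}
The critical values do not depend on the metrics, perturbations or sections. Indeed, two sets of choices for $a$ can be included as two objects of one category, and these objects are isomorphic modulo the parameters. Changing the trivializations at the critical points only rescales the generators.

There is a diffeomorphism of $U$, supported in the half-ball, which preserves the tangle $a$ and induces $g$. It carries one set of choices for $a$ to another, and identifies the moduli spaces. It preserves $N$. It also permutes the $\nu_i$, since reversing the orientation of a sheet replaces $L$ by $L^{-1}$ as well. If it reverses an arc, then $\theta_e$ and $\lambda_e$ are rescaled by units.

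The rule of \cite{KM1} comparing orientations after adding instantons and monopoles does not use an orientation of the singular surface. So the orientations on the polygon with $k$ inputs are preserved up to one overall sign $\eta_k$. Gluing gives $\eta_k=\eta_2^{k-1}$, and these signs are removed by multiplying all generators by $\eta_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}(1)]
If $\ep_i\ne\ep_{i+1}$, some compatible crossingless matching contains the arc $(i,i+1)$. By Lemma~\ref{lem:symmetry} we may exchange these two points. So all the $v_\ep$ are given by one function $v(q;\sigma^+;\sigma^-)$ of the ordered lists of variables at the positive and negative points.

Walls correspond to bijections between the two lists, that is, to elements of the symmetric group $\mathfrak S_n$. We may assume $n\geq2$. For alternating $\ep$, both the identity and the transposition $s=(12)$ are crossingless matchings. By Lemma~\ref{lem:symmetry}, $v$ is invariant under $(g,g)$ and $(g,sgs)$ for all $g\in\mathfrak S_n$. It is therefore invariant under the elements $(1,g^{-1}sgs)$, which generate all even permutations of $\sigma^-$. Such permutations take every wall to one of two crossingless walls. The function $\widetilde\Pi$ has the same symmetries, so Lemma~\ref{lem:onewall} shows that $\cA^\sharp$ has Seiberg--Witten type. Its link complexes were identified in Proposition~\ref{prop:inst}.
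\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Apply Theorem~\ref{thmB} to $\cA^\sharp$ and to choice (II) in Proposition~\ref{prop:model}. This gives a filtered quasi-isomorphism between the cube complex and $\Hom(\cE_o,\Psi_\beta\cE_o)$, as complexes of flat $R$-modules. Set $\zeta=1$. The potential becomes \eqref{eq:W} and $\cE_o$ becomes $\cE$. The cube complex then computes $I^\sharp(\link;\ZZ)$, by \cite[Theorem 6.8]{KM1} and excision.
\end{proof}

\section{Implications and future directions}\label{sec:future}

\subsection{Other versions}
For a knot, $\dim I^\sharp(K;\FF_2)=2\dim I^\natural(K;\FF_2)$ \cite{KM4}. So Theorem~\ref{thmA} computes the dimension of the reduced group that pillowcase homology is meant to recover.

The proof also identifies the cube complexes over $R$. The model with local coefficients is obtained by replacing $z-1$ with $z-\zeta$ in the definition of $S_n$, and using
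$$W=B_{n-1}+C_{n-1}+(-\zeta)^{-n}(B_0+C_0).$$

\subsection{The prime 2}
The curve $x^2=(z-1)^2/z$ has a node at $z=1$ in every characteristic except $2$, where it has a cusp. We expect that the node accounts for the relation with knot Floer homology, and that the cusp makes $I^\natural(K;\FF_2)$ a different theory. We have not proved either statement.

\subsection{What remains}
Theorem~\ref{thmA} does not keep track of the $\ZZ/4$ grading, and does not give $I^\natural$ over $\ZZ$. It is also not a statement about Lagrangian Floer homology, so it does not prove the bounding cochain conjecture of \cite{CHKK}. It does offer a way to approach Atiyah--Floer statements without comparing moduli spaces. Suppose a symplectic theory of traceless character varieties gives a deformation of the arc algebra, and a lift of each $P_\beta$. By Theorem~\ref{thmB}, to identify that theory with $I^\sharp$ it would suffice to compute its critical values to first order along the walls.

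\appendix
\section{Notions from homological algebra}\label{app}

Our $A_\infty$ structures are $\ZZ/2$-graded, and are defined on modules $V[[w]]$ over a power series ring. Curvatures vanish modulo $w$, and reductions modulo $w$ are cohomologically unital.

\subsection{Modules with curvature}
A module of curvature $v$ over $\cA$ is a space $M$ with an odd coderivation of the completed bar construction $M\otimes T(\cA)$ whose square is $\pm v$. The sign is fixed so that an object with $\mu_0=v\cdot1$ represents a module of curvature $v$. Such modules pull back along curved $A_\infty$ functors. The pre-morphisms between modules of curvatures $v$ and $v'$ carry an odd operator with square $\pm(v-v')$.

\subsection{Transfer}
Suppose that the reduction of a curved $A_\infty$ category has free cohomology $H'$. Then there is a curved structure on $H'[[w]]$ and a functor from it to the given category which is a quasi-isomorphism modulo $w$. We call this a minimal model. It is built by Kadeishvili's induction, first on the number of inputs and then on the order in $w$, and gradings can be respected. The linear term of its curvature is the class of the linear term of the original curvature. The same construction applies to modules and factorizations. For a finitely filtered module it gives a structure on the cohomology of the associated graded.

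\subsection{Obstructions}
Suppose an $A_\infty$ structure, module structure or morphism satisfies its equation below a given degree. The error in that degree is a cocycle for the differential defined by the leading term, and can be removed if it is a coboundary. If two solutions first differ by a coboundary $\delta f$, then the isomorphism $\mathrm{id}+f$ removes the difference. The equation for an $A_\infty$ structure is $\mu\circ\mu=0$, so none of these steps involves division, and they are valid over $\ZZ$.

\end{document}
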